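\documentclass[english]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{cnstr}[thm]{Construction}
\newtheorem{question}[thm]{Question}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\CP}{\mathbb{CP}^\infty}
\newcommand{\BPn}[1]{BP\langle #1\rangle}
\newcommand{\eps}{\varepsilon}

\begin{document}

\begin{abstract}
We prove that the Brown--Peterson spectrum $BP$ admits no $H_\infty$-ring structure, at any prime. The same holds for $\BPn{n}$ when $n\geq 4$, and $\BPn{3}$ admits no $H_\infty^2$-ring structure. The obstruction comes from the Frobenius of an $H_\infty$-ring, computed modulo the square of the augmentation ideal. We also show that there is no $H_\infty$-ring map from $MU$ to Snaith's ring $\Sigma^\infty_+BU[\beta^{-1}]$, which answers a question of Hahn and Yuan.
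\end{abstract}

\title{$H_\infty$-Structures on Brown--Peterson Spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\tableofcontents

\section{Introduction}

Complex cobordism carries power operations, and much of what is known about it, beginning with Quillen's work \cite{Qui71}, depends on them. After localizing at a prime $p$, the spectrum $MU$ splits into shifted copies of the Brown--Peterson spectrum $BP$, with
\[
\pi_*BP=\Z_{(p)}[v_1,v_2,\dots],\qquad |v_i|=2(p^i-1).
\]
It is an old question whether $BP$ has power operations of its own. The structure which encodes them is that of an \emph{$H_\infty$-ring} \cite{BMMS}: a spectrum $R$ with maps $(R^{\wedge j})_{h\Sigma_j}\to R$ which are compatible with products and with iteration up to homotopy. We show that the answer is no.

\begin{thm}\label{thm:main}
Let $p$ be any prime. The spectrum $BP$ admits no $H_\infty$-ring structure. Neither do the truncated spectra $\BPn{n}$ for $n\geq 4$, nor the $p$-completions of any of these spectra.
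\end{thm}

No compatibility with $MU$ or with the usual multiplication is assumed, and $\BPn{n}$ may be defined using any choice of the generators $v_i$.

Every $\E_\infty$-ring is an $H_\infty$-ring, but there are $H_\infty$-structures which come from no $\E_\infty$-structure \cite{Noe14}. Theorem \ref{thm:main} therefore strengthens the theorem of Lawson \cite{Law18} and Senger \cite{SenBP} that these spectra are not $\E_\infty$-rings. It shows that the failure has nothing to do with higher coherence. It can be seen in the homotopy category, using only the $p$-th and $p^2$-th extended powers.

The operations on $MU$ have a further property: they come with compatible Thom classes, which make $MU$ an \emph{$H_\infty^2$-ring}. For this structure the obstruction appears one step earlier.

\begin{thm}\label{thm:three}
At every prime, neither $\BPn{3}$ nor its $p$-completion admits an $H_\infty^2$-ring structure.
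\end{thm}

This is sharp at $p=2$. There, a form of $\BPn{2}$ is an $\E_\infty$-ring \cite{LN12} with an $\E_\infty$-orientation \cite{SenOr}, and hence an $H_\infty^2$-ring.

\subsection{Background and motivation}

May asked in 1975 whether $BP$ is an $\E_\infty$-ring \cite{May75}. The $H_\infty$ version was taken up by McClure \cite[Ch.~VIII, \S7]{BMMS}, who found a formal group criterion for the existence of an $H_\infty^2$-structure compatible with Quillen's map $MU\to BP$. Johnson and Noel \cite{JN10} showed that the criterion fails for $p\leq 13$. Other structured maps between $MU$ and $BP$ have been excluded by Hu, Kriz and May \cite{HKM}, by Senger \cite{SenBP}, and by Carmeli and Luecke \cite{CL25}. All of these results concern a map to or from $MU$, and they allow for a structure on $BP$ which is unrelated to $MU$.

In the positive direction, Basterra and Mandell proved that $BP$ is an $\E_4$-ring \cite{BM13}. May's question was settled by Lawson, who showed that $BP$ and $\BPn{n}$, $n\geq 4$, are not $\E_{12}$-rings at $p=2$. Senger then showed that they are not $\E_{2(p^2+2)}$-rings at odd primes. Both proofs use secondary power operations, whose definition needs coherence data that an $H_\infty$-structure does not supply. To our knowledge, the $H_\infty$ question has remained open at every prime.

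Our view of the Frobenius as a source of constraints follows the work of Carmeli, Nikolaus and Yuan on spherical group rings \cite{CNY}. They use the Tate-valued Frobenius of \cite{NS} to put a lift of Frobenius on $\pi_0$ of a commutative ring Moore spectrum. This turns a question about ring spectra into one about $\delta$-rings. They then pass to the quotient by the square of an augmentation ideal, where the operation becomes semilinear and can be compared with its effect on the tautological units \cite[\S\S 2.1, 2.2, 2.4]{CNY}.

Our argument has a similar shape, with the formal group of $R$ in place of a group ring. By work of Ando, Hopkins and Strickland \cite{And95,AHS}, the Frobenius now takes the form of an isogeny with kernel of order $p$. Modulo $p$ and the square of the ideal $I=(v_1,v_2,\dots)$, the formal group is a first-order deformation of the additive group, and the isogeny deforms $z\mapsto z^p-\tau z$. There is a \emph{tautological} deformation of this isogeny, obtained from the Teichm\"uller lift $[\tau]$, and the Frobenius can differ from it only by an additive polynomial.

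The constraint arises on applying the Frobenius twice. The quotient by a subgroup $C_p\times C_p$ can be formed in two orders, and the results must agree. Composites of tautological isogenies fail to agree, by a term which comes from the carry in the addition of Witt vectors,
\[
[\tau_1^p]+[\tau_2]\neq[\tau_1^p+\tau_2].
\]
We show that no additive correction can cancel this term.

The argument does not lower the bounds $12$ and $2(p^2+2)$ above. It also leaves one case undecided.

\begin{question}
Does some form of $\BPn{3}$ admit an $H_\infty$-ring structure?
\end{question}

\subsection{Outline and further results}

The proof has three parts, and is followed by a second application.

\textbf{\S\ref{sec:frob}: The Frobenius of an $H_\infty$-ring.} We recall the operations and the symmetry of their square. We also isolate the property of $BP$ that is used, which we call being \emph{$N$-typical}. It says that $v_1,\dots,v_N$ are indecomposable and that there are no other generators in degrees below $2p^{N-1}$.

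\textbf{\S\ref{sec:def}: First-order deformations.} We construct the tautological isogenies and compose them. We then determine the Frobenius of an $N$-typical ring modulo $(p,I^2)$, up to finitely many constants in $\F_p$.

\textbf{\S\ref{sec:end}: The obstruction.} We compare one coefficient in the two composites, and obtain the following common generalization of Theorems \ref{thm:main} and \ref{thm:three}.

\begin{thm}\label{thm:general}
No $H_\infty$-ring is $4$-typical, and no $H_\infty^2$-ring is $3$-typical.
\end{thm}

\textbf{\S\ref{sec:snaith}: Orientations of Snaith's ring.} Hahn and Yuan showed that Snaith's model $\Sigma^\infty_+BU[\beta^{-1}]$ for periodic complex bordism differs from the Thom spectrum as an $\E_\infty$-ring. They asked whether it nevertheless receives an $\E_\infty$-ring map from $MU$ \cite[Question 4]{HY}. Applying the Frobenius twice settles this as well.

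\begin{thm}\label{thm:snaith}
There is no $H_\infty$-ring map, and hence no $\E_\infty$-ring map,
\[
MU\longrightarrow\Sigma^\infty_+BU[\beta^{-1}].
\]
This remains true after localizing or completing the target at $2$.
\end{thm}

\section{The Frobenius of an $H_\infty$-ring}\label{sec:frob}

In this section we collect the topological input. Ring spectra are homotopy associative and homotopy commutative. We write $R^*(X)$ for the direct sum of the groups $R^k(X)$. Accordingly, $R_*[[x_1,\dots,x_m]]$ denotes the ring of finite sums of homogeneous power series, with each $x_i$ in cohomological degree $2$.

\subsection{Power operations}

Write $D_jX=(X^{\wedge j})_{h\Sigma_j}$. An $H_\infty$-ring has structure maps $\xi_j\colon D_jR\to R$, compatible up to homotopy with the natural maps $D_jR\wedge D_kR\to D_{j+k}R$ and $D_jD_kR\to D_{jk}R$. An $H_\infty^2$-ring has maps $D_j\Sigma^{2k}R\to\Sigma^{2jk}R$ for all $k\in\Z$, subject to the analogous conditions \cite[Ch.~I]{BMMS}.

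\begin{cnstr}\label{cnstr:P}
Let $R$ be a complex oriented $H_\infty$-ring, and let $A$ be a finite abelian group with complex regular representation $\rho_A$. Choose a Thom class $U_A$ for $\rho_A$ which restricts to $1$ on a fiber. If $R$ is an $H_\infty^2$-ring, we take the Thom class provided by that structure.

Regard $y\in R^{2k}(X)$ as a map $\Sigma^{-2k}\Sigma^\infty_+X\to R$. Form $\xi_{|A|}\circ D_{|A|}(y)$, and restrict along the regular embedding $A\to\Sigma_{|A|}$ and the diagonal of $X$. This gives a class
\[
P_A^0(y)\in R^0(BA^{-k\rho_A}\wedge X_+).
\]
We set
\[
P_A(y):=U_A^k\cdot P_A^0(y)\in R^{2k|A|}(BA\times X),
\]
and abbreviate $P:=P_{C_p}$.
\end{cnstr}

Let $t\in R^2(BC_p)$ be the Euler class of a faithful character. We use the following standard facts \cite[Ch.~VIII]{BMMS}, \cite{Qui71}.
\begin{enumerate}
\item[(P1)] The operation $P_A$ is natural in $X$, multiplicative and unital. It commutes with $H_\infty$-maps which preserve the chosen Thom classes.
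\item[(P2)] The class $P(y+y')-P(y)-P(y')$ is a transfer along $X\to BC_p\times X$. In particular it is annihilated by $t$.
\item[(P3)] For $R=MU$ or $H\F_p$ with the usual Thom classes, and for a line bundle $L$, we have $P_A(c_1L)=\prod_\chi c_1(L\otimes\chi)$. The product runs over the characters of $A$.
\end{enumerate}
Thus $P$ becomes a ring homomorphism once $t$ is inverted. For an $\E_\infty$-ring it is, up to powers of an Euler class, the map induced by the Tate-valued Frobenius. We refer to it as the \emph{Frobenius} of $R$ in general.

The next lemma is the usual source of Adem relations. We include the proof in order to keep track of the Thom classes.

\begin{lem}\label{lem:sym}
Let $y\in R^2(X)$, let $V=C_p\times C_p$, and let $\sigma$ be the automorphism of $V$ which exchanges the factors. There is a unit $u\in R^0(BV)$ such that
\[
\sigma^*P(P(y))=u\cdot P(P(y))\quad\text{in }R^{2p^2}(BV\times X).
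\]
If $R$ is an $H_\infty^2$-ring, we may take $u=1$.
\end{lem}

\begin{proof}
Let $\rho$ and $\rho'$ be the regular representations of the inner and outer copies of $C_p$, with Thom classes $U$ and $U'$. Then $\rho_V=\rho\otimes\rho'$. The operation $P^0$ is also defined, and multiplicative, on the cohomology of Thom spectra. The compatibility of the $\xi_j$ with $D_pD_p\to D_{p^2}$ says that $P^0P^0(y)=P_V^0(y)$. Hence
\[
P(P(y))=(U')^p\cdot P^0(U)\cdot P^0_V(y).
\]
The class $P^0(U)$ restricts to $1$ on a fiber, so it is a Thom class for $(\rho-p)\otimes\rho'$. Therefore $(U')^pP^0(U)$ is a Thom class for $\rho_V$.

As a permutation of the set $V$, the map $\sigma$ is an element of $\Sigma_{p^2}$, and conjugation by it induces $\sigma$ on the regular subgroup $V$. So $\sigma^*$ fixes $P_V^0(y)$. It carries the Thom class to another Thom class, which differs from the first by a unit $u$.

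In the $H_\infty^2$ case, the iteration axiom says that $P(P(y))$ itself is restricted from $B\Sigma_{p^2}\times X$. It is then fixed by $\sigma^*$.
\end{proof}

\subsection{Typical ring spectra}

Let $R$ be a $p$-local ring spectrum with homotopy in even nonnegative degrees. It has a $p$-typical complex orientation. This gives a class $z\in R^2(\CP)$, a formal group law $F$, and elements $v_i\in R_{2(p^i-1)}$, the images of the Hazewinkel generators. Let $I\subset R_*$ be the ideal of elements of positive degree, and put $Q=I/(pI+I^2)$.

\begin{defn}\label{defn:typical}
We say that $R$ is \emph{$N$-typical} if, for some $p$-typical orientation, the following hold.
\begin{enumerate}
\item We have $R_0/p=\F_p$, and $p,v_1$ is a regular sequence in $R_*$.
\item The elements $v_1,\dots,v_N$ are nonzero in $Q$.
\item The elements $v_1,\dots,v_{N-1}$ span $Q$ in degrees less than $2p^{N-1}$.
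\end{enumerate}
\end{defn}

\begin{lem}\label{lem:BP}
Let $1\leq N\leq n\leq\infty$, and write $\BPn{\infty}=BP$. Every ring spectrum whose underlying spectrum is $\BPn{n}$, or its $p$-completion, is $N$-typical.
\end{lem}

\begin{proof}
Let $R$ be such a ring spectrum, and let $BP\to R$ be a $p$-typical orientation. The unit generates $\pi_0R$ over $\Z_{(p)}$, respectively $\Z_p$, so this map is an isomorphism on $H^0(-;\F_p)$.

The module $H^*(R;\F_p)$ is the quotient of the Steenrod algebra by the left ideal generated by $Q_0,\dots,Q_n$. Since it is cyclic, the map to $H^*(BP;\F_p)$ is the canonical surjection. The induced map of Adams $E_2$-terms is therefore the projection
\[
\F_p[v_0,v_1,\dots]\longrightarrow\F_p[v_0,\dots,v_n].
\]
Both spectral sequences collapse. So $R_*$ is the polynomial ring on $v_1,\dots,v_n$ over $\Z_{(p)}$, respectively $\Z_p$.
\end{proof}

\begin{lem}\label{lem:BV}
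If $R$ is $N$-typical and $r\leq 2$, then
\[
R^*\big((BC_p)^r\times(\CP)^m\big)=R_*[[t_1,\dots,t_r,z_1,\dots,z_m]]/([p](t_1),\dots,[p](t_r)).
\]
\end{lem}

\begin{proof}
By the Gysin sequence, it is enough to see that $[p](t_1),[p](t_2)$ is a regular sequence. The lowest coefficient of $[p](t_1)$ is $p$, and modulo $p$ its lowest coefficient is $v_1$. So $[p](t_1)$ is not a zero divisor, either in $R_*[[t_1]]$ or modulo $p$. It follows that $R_*[[t_1]]/[p](t_1)$ has no $p$-torsion. Hence $[p](t_2)=pt_2+\cdots$ is not a zero divisor over this ring.
\end{proof}

\section{First-order deformations}\label{sec:def}

We now compute the Frobenius modulo $(p,I^2)$. The algebraic model is set up in \S\ref{sub:taut} and compared with the topology in \S\ref{sub:first}.

Throughout, $K$ is a field of characteristic $p$ and $K[\eps]=K[\eps]/(\eps^2)$. An \emph{additive polynomial} is one of the form $\sum b_jw^{p^j}$ with $b_j\in K$. We write
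\[
C(x,y)=\frac{x^p+y^p-(x+y)^p}{p},\qquad \varphi_\tau(z)=z^p-\tau z.
\]

\subsection{Tautological isogenies}\label{sub:taut}

For a $K$-algebra $B$, let $W_2(B)$ be the ring of Witt vectors of length two, and let $[x]=(x,0)$. We recall that
\begin{gather*}
(x_0,x_1)+(y_0,y_1)=(x_0+y_0,\ x_1+y_1+C(x_0,y_0)),\\
[\tau]\cdot(x_0,x_1)=(\tau x_0,\tau^px_1),
\end{gather*}
and that $\mathrm{Fr}(x_0,x_1)=(x_0^p,x_1^p)$ is a ring endomorphism.

\begin{defn}
For an additive polynomial $b$, define a formal group law over $K[\eps]$ by
\[
F_b(x,y)=x+y+\eps\, b(C(x,y)).
\]
Define $\pi_b\colon W_2(B)\to B[\eps]$ by $\pi_b(x_0,x_1)=x_0+\eps\, b(x_1)$.
\end{defn}

The addition formula shows that $\pi_b(\xi+\eta)=F_b(\pi_b\xi,\pi_b\eta)$. Since $p[z]=(0,z^p)$, the $p$-series of $F_b$ is $\eps\, b(z^p)$.

\begin{cnstr}
Let $\tau\in K^\times$. The operator $\widetilde\varphi_\tau=\mathrm{Fr}-[\tau]$ is an additive endomorphism of $W_2(B)$. It satisfies
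\[
\widetilde\varphi_\tau[z]=(\varphi_\tau(z),\Gamma_\tau(z)),\qquad
\widetilde\varphi_\tau(0,y)=(0,\varphi_{\tau^p}(y)),
\]
where $\Gamma_\tau(z)$ is a universal form of degree $p$ in $z^p$ and $\tau z$ over $\F_p$. For an additive polynomial $b'$, we put
\[
\tau^*b':=-\tau^{-1}\,b'\circ\varphi_{\tau^p},
\]
and define the \emph{tautological isogeny}
\[
\lambda_{\tau,b'}(z):=\pi_{b'}(\widetilde\varphi_\tau[z])=\varphi_\tau(z)+\eps\, b'(\Gamma_\tau(z)).
\]
\end{cnstr}

\begin{lem}\label{lem:taut}
Let $b=\tau^*b'$. Then $\lambda_{\tau,b'}\circ\pi_b=\pi_{b'}\circ\widetilde\varphi_\tau$, and $\lambda_{\tau,b'}$ is a homomorphism $F_b\to F_{b'}$. Any polynomial homomorphism $F_b\to F_{b'}$ which reduces to $\varphi_\tau$ modulo $\eps$ has the form $\lambda_{\tau,b'}+\eps h$ with $h$ additive.
\end{lem}

\begin{proof}
Write $\lambda=\lambda_{\tau,b'}$. The derivative of $\varphi_\tau$ is $-\tau$, so
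\[
\lambda(x_0+\eps\, b(x_1))=\lambda(x_0)-\eps\,\tau\, b(x_1)=\lambda(x_0)+\eps\, b'(\varphi_{\tau^p}(x_1)).
\]
The right-hand side is $\pi_{b'}\widetilde\varphi_\tau([x_0]+(0,x_1))$, which proves the first claim. Evaluating it on $[x]+[y]$ gives $\lambda(F_b(x,y))=F_{b'}(\lambda x,\lambda y)$. Finally, the homomorphism equation for $\lambda+\eps h$ differs from that for $\lambda$ by $\eps(h(x+y)-h(x)-h(y))$.
\end{proof}

Tautological isogenies do not compose tautologically. The following formula for the discrepancy is the source of our obstruction.

\begin{prop}\label{prop:compose}
Let $\tau_1,\tau_2\in K^\times$, let $b''$ be additive, and put $b'=\tau_2^*b''$. Set $d_1=\tau_1^p+\tau_2$ and $d_0=\tau_1\tau_2$. Then
\[
\lambda_{\tau_2,b''}(\lambda_{\tau_1,b'}(z))=\Psi(z)-\eps\, b''\big(C(\tau_1^p,\tau_2)\,z^{p^2}\big),
\]
where $\Psi(z)=\pi_{b''}\big([z^{p^2}]-[d_1z^p]+[d_0z]\big)$ depends only on $d_0$, $d_1$ and $b''$.
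\end{prop}

\begin{proof}
By Lemma \ref{lem:taut}, the left-hand side is $\pi_{b''}(\widetilde\varphi_{\tau_2}\widetilde\varphi_{\tau_1}[z])$. We have
\[
\widetilde\varphi_{\tau_2}\widetilde\varphi_{\tau_1}[z]=[z^{p^2}]-([\tau_1^p]+[\tau_2])[z^p]+[d_0z].
\]
Moreover $[\tau_1^p]+[\tau_2]=[d_1]+(0,C(\tau_1^p,\tau_2))$, and $(0,y)[z^p]=(0,yz^{p^2})$. The formula follows because $\pi_{b''}(\xi-(0,y))=\pi_{b''}(\xi)-\eps\, b''(y)$.
\end{proof}

\subsection{The Frobenius modulo $I^2$}\label{sub:first}

For the rest of this section, $R$ is an $N$-typical $H_\infty$-ring with $N\geq 2$. We have $R_*/(p,I^2)=\F_p\oplus Q$. Choose a graded linear retraction of $Q$ onto the span of $v_1,\dots,v_N$. It determines a graded ring homomorphism
\[
R_*\longrightarrow\Lambda:=\F_p[v_1,\dots,v_N]/(v_1,\dots,v_N)^2.
\]

\begin{cnstr}[Test homomorphisms]\label{cnstr:test}
For an additive polynomial $b=\sum_{i=1}^Na_iw^{p^{i-1}}$, let
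\[
\theta_b\colon R_*\to\Lambda\to K[\eps]
\]
be the homomorphism with $v_i\mapsto\eps a_i$.

Modulo decomposables, the logarithm of the universal $p$-typical law is $z+\sum(v_i/p)z^{p^i}$. We also have
\[
\frac{x^{p^i}+y^{p^i}-(x+y)^{p^i}}{p}\equiv C(x,y)^{p^{i-1}}\pmod p.
\]
Hence $\theta_b$ carries $F$ to $F_b$.

Now let $r\leq 2$, and let $t_1,\dots,t_r\in K$ satisfy $b(t_i^p)=0$. By Lemma \ref{lem:BV}, the map $\theta_b$ extends to a ring homomorphism
\[
\theta\colon R^*\big((BC_p)^r\times(\CP)^m\big)\longrightarrow K[\eps][z_1,\dots,z_m]
\]
which sends the $i$-th Euler class to $t_i$. There is no issue of convergence, because $\theta_b$ vanishes on $R_{2d}$ for $d\geq p^N$. For the same reason, $\theta$ vanishes in cohomological degrees $\leq-2p^N$.
\end{cnstr}

Fix a homogeneous series $f(T,Z)\in R_*[[T,Z]]$ which represents the class $P(z)\in R^{2p}(BC_p\times\CP)$. Here $T$ stands for the Euler class.

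The truncation $R\to H\F_p$ is an $H_\infty$-map, since $D_jR$ is connective and maps $D_jR\to H\F_p$ are determined on $\pi_0$. So (P1) and (P3) give $f\equiv Z^p-T^{p-1}Z$ modulo $(p,I)$. The image of $f$ over $\Lambda$ is therefore
\[
Z^p-T^{p-1}Z+\sum_{i=1}^Nv_i\,g_i(T,Z),
\]
where $g_i\in\F_p[T,Z]$ is homogeneous of degree $p^i+p-1$. Applying $\theta_b$ to the coefficients of $f$ gives the polynomial
\begin{equation}\label{eq:fb}
f_b(T,Z)=Z^p-T^{p-1}Z+\eps\sum_{i=1}^Na_i\,g_i(T,Z).
\end{equation}

The next proposition says that the Frobenius carries test homomorphisms to test homomorphisms. It is the only place where condition (3) of Definition \ref{defn:typical} is used.

\begin{prop}\label{prop:closed}
Let $t\in K^\times$ and $\tau=t^{p-1}$. Let $b'$ be additive of degree at most $p^{N-2}$, and put $b=\tau^*b'$, so that $b(t^p)=0$. Let $X=(BC_p)^r\times(\CP)^m$ with $r\leq1$. Let $\theta$ be a test homomorphism on $R^*(BC_p\times X)$ which extends $\theta_b$ and sends the first Euler class to $t$.
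\begin{enumerate}
\item For a homogeneous series $G$ over $R_*$ and classes $y_1,\dots,y_l\in R^2(X)$, we have
\[
\theta P\big(G(y_1,\dots,y_l)\big)=G^{\theta_{b'}}(\theta Py_1,\dots,\theta Py_l),
\]
where $G^{\theta_{b'}}$ is obtained by applying $\theta_{b'}$ to the coefficients of $G$.
\item The polynomial $f_b(t,z)$ is a homomorphism $F_b\to F_{b'}$.
\end{enumerate}
\end{prop}

\begin{proof}
Since $t$ is invertible in $K$, the composite $\theta P$ is a ring homomorphism by (P1) and (P2). Let $\theta'\colon R_*\to K[\eps]$ be its restriction to the coefficients.

If $y\in R_{2d}$, then $P(y)$ is a series with coefficients in degrees at least $2pd$. So $\theta'(y)\in\eps K$ for $d>0$, and $\theta'(y)=0$ for $d\geq p^{N-1}$. Thus $\theta'$ kills $p$, the ideal $I^2$, and all elements of degree at least $2p^{N-1}$. The quotient of $R_*$ by these elements has basis $1,v_1,\dots,v_{N-1}$, because $R$ is $N$-typical. Hence $\theta'=\theta_{\bar b}$ for a unique additive polynomial $\bar b$ of degree at most $p^{N-2}$.

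We next prove (1) with $\bar b$ in place of $b'$. It is clear when $G$ is a polynomial. In general, write $G$ as a polynomial plus a finite sum $\sum_{|\alpha|=M}x^\alpha G_\alpha$, where $x^\alpha$ runs over the monomials of degree $M$. For large $M$, the classes $P(G_\alpha(y))$ lie in cohomological degrees below $-2p^N$, so $\theta$ kills them. For large $M$ the coefficients of $G_\alpha$ are also killed by $\theta'$. So the sum contributes nothing to either side.

Now take $X=\CP\times\CP$ and apply this to $c_1(L_1\otimes L_2)=F(z_1,z_2)$. By the naturality of $P$, we get
\[
f_b(t,F_b(z_1,z_2))=F_{\bar b}\big(f_b(t,z_1),f_b(t,z_2)\big).
\]
So $f_b(t,z)$ is a homomorphism $F_b\to F_{\bar b}$, and in particular it commutes with the $p$-series. This says that
\[
-\tau\, b(z^p)=\bar b(\varphi_\tau(z)^p)=\bar b(\varphi_{\tau^p}(z^p)).
\]
Therefore $\bar b\circ\varphi_{\tau^p}=b'\circ\varphi_{\tau^p}$, and so $\bar b=b'$.
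\end{proof}

We can now describe the Frobenius to first order.

\begin{prop}\label{prop:shape}
There are constants $c_{j,m}\in\F_p$, for $0\leq j\leq N-2$ and $0\leq m\leq j+2$, with the following property. Put
\[
h_j(T,Z)=\sum_{m=0}^{j+2}c_{j,m}\,T^{p^{j+2}-p^m}Z^{p^m}.
\]
Then for all $K$, all $t\in K^\times$ with $\tau=t^{p-1}$, and all $b'=\sum_{j=0}^{N-2}b'_jw^{p^j}$, we have
\[
f_{\tau^*b'}(t,z)=\lambda_{\tau,b'}(z)+\eps\sum_{j=0}^{N-2}b'_j\,h_j(t,z).
\]
\end{prop}

\begin{proof}
We have
\begin{equation}\label{eq:pull}
\tau^*(w^{p^j})=-\tau^{-1}w^{p^{j+1}}+\tau^{p^{j+1}-1}w^{p^j}.
\end{equation}
The $\eps$-coefficients of $f_{\tau^*b'}$ and of $\lambda_{\tau,b'}$ are both linear in $b'$. By \eqref{eq:fb}, the required identity therefore holds with
\[
h_j(t,z):=-\tau^{-1}g_{j+2}(t,z)+\tau^{p^{j+1}-1}g_{j+1}(t,z)-\Gamma_\tau(z)^{p^j}.
\]
This is an element of $\F_p[t^{\pm1},z]$ which is homogeneous of degree $p^{j+2}$. Its degree in $z$ is at most $p^{j+2}+p-1$, which is less than $p^{j+3}$.

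Take $K=\F_p(t)$ and $b'=w^{p^j}$. By Proposition \ref{prop:closed}(2) and Lemma \ref{lem:taut}, the polynomial $h_j$ is additive in $z$. So it has the stated form.
\end{proof}

\section{The obstruction}\label{sec:end}

We now evaluate $P(P(z))$ under a test homomorphism which is symmetric in the two Euler classes. Let $K=\F_p(s,t)$, and let $\sigma$ be the automorphism of $K$ which exchanges $s$ and $t$. Put
\[
\tau_1=t^{p-1},\qquad s'=\varphi_{\tau_1}(s),\qquad\tau_2=(s')^{p-1}.
\]
Then
\begin{equation}\label{eq:dickson}
\varphi(z):=\varphi_{\tau_2}(\varphi_{\tau_1}(z))=\prod_{v\in\F_ps+\F_pt}(z-v)=z^{p^2}-d_1z^p+d_0z.
\end{equation}
So $d_1=\tau_1^p+\tau_2$ and $d_0=\tau_1\tau_2$ are fixed by $\sigma$. They are the Dickson invariants. The carry $C(\tau_1^p,\tau_2)$ is not fixed, even after the corrections that will be available to us.

\begin{lem}\label{lem:asym}
For all $\alpha,\gamma\in\F_p$, the polynomial
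\[
e=-C(\tau_1^p,\tau_2)+\alpha\,\tau_1^{p^2}+\gamma\,\tau_2^{p}\in\F_p[s,t]
\]
satisfies $\sigma(e)\neq e$.
\end{lem}

\begin{proof}
Set $s=1$, write $y=t^{p-1}$, and work modulo $y^2$. We have $\tau_1=y$ and $\tau_2=(1-y)^{p-1}$. Since $C(x,x')$ is divisible by $x$, this gives $e\equiv\gamma$.

On the other hand, $\sigma(\tau_1)=1$ and $\sigma(\tau_2)=(t^p-t)^{p-1}\equiv y$. Since $C(1,x)\equiv-x$ modulo $x^2$, this gives $\sigma(e)\equiv\alpha+y$. The coefficients of $y$ differ.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
Suppose that $R$ is an $N$-typical $H_\infty$-ring, where either $N=4$, or $N=3$ and $R$ is an $H_\infty^2$-ring. Let $j=N-3$, and define
\[
b''=w^{p^j},\qquad b'=\tau_2^*b'',\qquad b=\tau_1^*b'.
\]
These have degrees $p^{N-3}$, $p^{N-2}$ and $p^{N-1}$. By \eqref{eq:dickson} we have
\[
b(z^p)=d_0^{-1}\varphi(z)^{p^{j+1}}.
\]
So $b$ is fixed by $\sigma$, and $b(s^p)=b(t^p)=0$. Let
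\[
\theta\colon R^*(BC_p\times BC_p\times\CP)\longrightarrow K[\eps][z]
\]
be the test homomorphism which extends $\theta_b$ and sends the outer and inner Euler classes to $t$ and $s$. Put $\Theta(z)=\theta(P(P(z)))$.

\emph{Computing $\Theta$.} The class $P(z)$ is the value of $f$ on the inner Euler class and $z$. Both of these are first Chern classes, so $P$ acts on them through $f$. By Proposition \ref{prop:closed}(1),
\[
\Theta(z)=f_{b'}\big(f_b(t,s),\,f_b(t,z)\big).
\]
We have $f_b(t,s)\equiv s'$ modulo $\eps$. By \eqref{eq:fb}, it follows that
\[
f_{b'}(f_b(t,s),Z)=f_{b'}(s',Z)+\eps\,\delta Z
\]
for some $\delta\in K$. Proposition \ref{prop:shape} and \eqref{eq:pull} give
\begin{align*}
f_b(t,z)&=\lambda_{\tau_1,b'}(z)-\eps\,\tau_2^{-1}\big(h_{j+1}(t,z)-\tau_2^{p^{j+1}}h_j(t,z)\big),\\
f_{b'}(s',Z)&=\lambda_{\tau_2,b''}(Z)+\eps\,h_j(s',Z).
\end{align*}
We substitute the first of these in the second. Using Proposition \ref{prop:compose} and the fact that $\varphi_{\tau_2}$ has derivative $-\tau_2$, we obtain $\Theta=\Psi+\eps\Delta$, where
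\begin{align*}
\Delta(z)={}&-C(\tau_1^p,\tau_2)^{p^j}z^{p^{j+2}}+h_{j+1}(t,z)-\tau_2^{p^{j+1}}h_j(t,z)\\
&+h_j(s',\varphi_{\tau_1}(z))+\delta\,\varphi_{\tau_1}(z).
\end{align*}

Consider the coefficient of $z^{p^{j+2}}$ in $\Delta$. The last term does not contribute, as it has degree $p$. The three terms involving $h_j$ and $h_{j+1}$ contribute, in order,
\[
c_{j+1,j+2}\,\tau_1^{p^{j+2}},\qquad
-c_{j,j+2}\,\tau_2^{p^{j+1}},\qquad
c_{j,j+1}\,\tau_2^{p^{j+1}}-c_{j,j+2}\,\tau_1^{p^{j+2}}.
\]
So the coefficient is $e^{p^j}$, where $e$ is the polynomial of Lemma \ref{lem:asym} with
\[
\alpha=c_{j+1,j+2}-c_{j,j+2},\qquad\gamma=c_{j,j+1}-c_{j,j+2}.
\]

\emph{Applying the symmetry.} Since $b$ is fixed by $\sigma$, we have $\theta\circ\sigma^*=\sigma\circ\theta$. Lemma \ref{lem:sym} then gives $\sigma(\Theta)=\theta(u)\Theta$. Modulo $\eps$, both $\Theta$ and $\sigma(\Theta)$ equal $\varphi$. So $\theta(u)=1+\eps u_1$ for some $u_1\in K$. The polynomial $\Psi$ is fixed by $\sigma$, and we conclude that
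\[
\sigma(\Delta)-\Delta=u_1\,\varphi(z).
\]
If $N=4$, the right-hand side has degree at most $p^2$, while $p^{j+2}=p^3$. If $N=3$, then $u=1$ and the right-hand side is zero. In both cases the coefficient of $z^{p^{j+2}}$ in $\Delta$ is fixed by $\sigma$. Hence $\sigma(e)=e$, which contradicts Lemma \ref{lem:asym}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:three}]
An $H_\infty$-structure on any of the spectra in question makes it a ring spectrum. By Lemma \ref{lem:BP}, this ring spectrum is $4$-typical in the cases of Theorem \ref{thm:main} and $3$-typical in the case of Theorem \ref{thm:three}. So Theorem \ref{thm:general} applies.
\end{proof}

\begin{rem}
The ring $MU_{(p)}$ satisfies conditions (1) and (2) of Definition \ref{defn:typical} for all $N$. It escapes the obstruction through its other polynomial generators, on which $\theta P$ need not vanish, so that Proposition \ref{prop:closed} fails. Theorem \ref{thm:general} shows that such generators cannot be avoided: an $H_\infty$-ring satisfying (1) and (2) for $N=4$ has an additional indecomposable in some degree less than $2p^3$.
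\end{rem}

\section{Orientations of Snaith's ring}\label{sec:snaith}

In this last section we prove Theorem \ref{thm:snaith}. An $H_\infty$-orientation gives a unit which is compatible with the Frobenius. As in \cite{CNY}, the point is that such units are very constrained. We show that the first coefficient of such a unit is either zero or that of the tautological unit.

Let $R$ be $\Sigma^\infty_+BU[\beta^{-1}]$, or its localization or completion at $2$, and let $E=H\F_2\wedge R$. Then
\[
E_*=\F_2[b_1^{\pm1},b_2,b_3,\dots],\qquad|b_i|=2i,
\]
where $b_1$ is the Hurewicz image of $\beta$. We use the orientation and the Thom classes of $E$ which come from $H\F_2$. The transfers in (P2) then vanish, and $P_{C_2\times C_2}=P\circ P$, so the operations are ring homomorphisms.

For $A=C_2$ or $C_2\times C_2$, let $V$ be the $\F_2$-vector space of first Chern classes of characters of $A$. We write $P_V$ for $P_A$, and put
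\[
\varphi_V(z)=P_V(z)=\prod_{v\in V}(z+v),\qquad e_V=\prod_{0\neq v\in V}v.
\]
When $V=\{0,v\}$, we write $P_v$ and $\varphi_v$.

\begin{defn}
A unit $m(z)=1+m_1z+m_2z^2+\cdots\in E^0(\CP)$ is \emph{coherent} if, for $V$ of rank one and two,
\begin{equation}\label{eq:coh}
\sum_{i\geq0}P_V(m_i)\,\varphi_V(z)^i=\prod_{v\in V}\frac{m(z+v)}{m(v)}.
\end{equation}
\end{defn}

The left-hand side is $P_V(m(z))$, as one sees by restricting to finite projective spaces. The two formulas in the next lemma go back to Priddy \cite{Pri75} and Quillen \cite{Qui71}; see also \cite[\S 3]{HY}.

\begin{lem}\label{lem:coh}
The tautological unit $b(z)=1+b_1z+b_2z^2+\cdots$ is coherent. If $g\colon MU\to R$ is an $H_\infty$-map, and $z\,m(z)\in E^2(\CP)$ is the image of the orientation of $MU$, then $m(z)$ is coherent.
\end{lem}

\begin{proof}
The class $b(z)$ is the image of $L-1\in[\CP,BU]$ under the $\E_\infty$-ring map $\Sigma^\infty_+BU\to E$. The power operation in $BU$ sends $L-1$ to
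\[
(L-1)\otimes\rho_A=\sum_\chi\big((L\otimes\chi-1)-(\chi-1)\big),
\]
which gives \eqref{eq:coh} for $b$.

For $m$, use the Thom class of $\rho_A$ coming from $MU$. By (P3), the operation then sends $z\,m(z)$ to $\prod_v(z+v)m(z+v)$. This Thom class is $\prod_vm(v)$ times the one coming from $H\F_2$. Hence
\[
\varphi_V(z)\,P_V(m(z))=\varphi_V(z)\prod_{v\in V}\frac{m(z+v)}{m(v)},
\]
and $\varphi_V(z)$ is not a zero divisor.
\end{proof}

The following argument was suggested by Serre's theorem that Steenrod-invariant varieties are unions of linear subspaces \cite{Ser65}, though it does not use that theorem.

\begin{prop}\label{prop:pole}
If $m(z)$ is coherent, then $m_1$ is $0$ or $b_1$.
\end{prop}

\begin{proof}
The coefficient of $z$ in \eqref{eq:coh} is
\[
e_V\,P_V(m_1)=\sum_{v\in V}\frac{m'(v)}{m(v)}.
\]
Let $V=\{0,s,t,s+t\}$. Adding the three identities for the lines in $V$, and comparing with the identity for $V$, we get
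\begin{equation}\label{eq:cocycle}
e_V\,P_V(m_1)=\sum_{0\neq v\in V}v\,P_v(m_1).
\end{equation}

Since $m_1$ has degree $2$, it is enough to show that it is a polynomial in the $b_i$. Suppose instead that $m_1=G/b_1^k$, where $k\geq1$ and $G\in\F_2[b_1,\dots,b_d]$ is not divisible by $b_1$. We may assume that $d\geq3$.

Specialize $b(z)$ to $\prod_{i=1}^d(1+z/r_i)$, where the $r_i$ are indeterminates. Write $G(r)$ and $b_1(r)=\sum1/r_i$ for the images of $G$ and $b_1$. We have
\[
\prod_{v\in V}\frac{1+(z+v)/r_i}{1+v/r_i}=1+\frac{\varphi_V(z)}{\varphi_V(r_i)},
\]
and similarly for each line in $V$. Since $b(z)$ is coherent, $P_V(b_l)$ therefore specializes to the expansion in $s$ and $t$ of $b_l(\varphi_Vr)$, where $\varphi_V$ is applied to each coordinate of $r$. So \eqref{eq:cocycle} becomes an identity of rational functions in $r$, $s$ and $t$:
\begin{equation}\label{eq:rational}
e_V\,\frac{G(\varphi_Vr)}{b_1(\varphi_Vr)^k}=\sum_{0\neq v\in V}v\,\frac{G(\varphi_vr)}{b_1(\varphi_vr)^k}.
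\end{equation}
We will find a point at which only the left-hand side has a pole.

Choose $s,t\in\overline\F_2$ which are linearly independent over $\F_2$. Choose $q\in(\overline\F_2^\times)^d$ with
\[
b_1(q)=0,\qquad G(q)\neq0,\qquad q_1\neq q_2.
\]
This is possible because the polynomials $b(z)$ of degree $d$ with $b_1=0$ and $G\neq0$ form a variety of dimension $d-1\geq2$, while those with all roots equal form a curve.

The solutions of $\varphi_Vr=q$ form a torsor under $V^d$. Fix $0\neq v\in V$, choose $v'\in V\setminus\{0,v\}$, and put $w=\varphi_v(v')\neq0$. Then $q_i=y_i(y_i+w)$, where $y_i=\varphi_v(r_i)$. Adding $v'$ to $r_i$ changes $b_1(\varphi_vr)$ by
\[
\frac1{y_i}+\frac1{y_i+w}=\frac w{q_i}.
\]
Doing this for $i=1$, for $i=2$, for both or for neither produces four distinct values, because $q_1\neq q_2$. So $b_1(\varphi_vr)$ vanishes for at most a quarter of the solutions $r$.

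There are only three choices of $v$. Hence there is a solution $r$ at which all three of the $b_1(\varphi_vr)$ are nonzero. Multiplying \eqref{eq:rational} by $b_1(\varphi_Vr)^k$ and evaluating at this point gives $e_VG(q)=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:snaith}]
Suppose that $g\colon MU\to R$ is an $H_\infty$-map, and let $m(z)$ be as in Lemma \ref{lem:coh}. Then $m_1=g_*(x_1)$, where $x_1$ generates $H_2(MU;\F_2)$. The $2$-cell of $MU$ is attached by $\eta$, so the dual of $\mathrm{Sq}^2$ sends $x_1$ to $1$. It therefore sends $m_1$ to $1$.

By Proposition \ref{prop:pole}, however, $m_1$ is $0$ or $b_1$. Both of these classes are spherical, so the dual of $\mathrm{Sq}^2$ kills them. This is a contradiction.
\end{proof}

\end{document}
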